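\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem}

\title{Universal linear orders and large continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cl}{cl}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\lft}{\mathrel{\triangleleft}}
\newcommand{\rest}{{\restriction}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\begin{document}

\begin{abstract}
A linear order of size $\aleph_1$ is \emph{universal} if it contains a copy of every linear order of that size. Such orders exist under the continuum hypothesis, and Shelah showed in 1980 that one can exist when $2^{\aleph_0}=\aleph_2$. We prove that their existence puts no bound on the continuum: it is consistent with $2^{\aleph_0}=\kappa$ for every regular $\kappa\geq\aleph_2$. In contrast, by a theorem of Kojman and Shelah, no regular cardinal strictly between $\aleph_1$ and the continuum carries a universal linear order. The proof uses a proper forcing with the $\aleph_2$-chain condition and needs no large cardinals.
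\end{abstract}

\maketitle

\section{Introduction}

One of the first theorems about ordered sets is Cantor's observation that every countable linear order embeds into the rationals. Call a linear order of size $\lambda$ \emph{universal} if every linear order of size $\lambda$ embeds into it. Hausdorff's theory of $\eta_\alpha$-sets, see \cite{Hausdorff}, carries Cantor's argument over to uncountable cardinals at the price of an assumption on cardinal arithmetic. In particular, the continuum hypothesis, $\CH$, yields a universal linear order of size $\aleph_1$. The order obtained in this way is saturated, and a saturated dense order of size $\aleph_1$ exists only under $\CH$. This leaves the problem of whether universal orders can exist below the continuum, and how far below.

In 1980, Shelah \cite{Sh100} constructed a model with a universal linear order of size $\aleph_1$ in which $2^{\aleph_0}=\aleph_2$. Later, Kojman and Shelah \cite{KS} proved that there is no universal linear order in any regular $\lambda$ with $\aleph_1<\lambda<2^{\aleph_0}$. Among the uncountable regular cardinals below the continuum, these two results leave one case, namely $\lambda=\aleph_1$ and $2^{\aleph_0}>\aleph_2$. To our knowledge it has remained open.

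For graphs the corresponding problem has long been understood. Shelah \cite{Sh175,Sh175a} obtained universal graphs of size $\aleph_1$ without $\CH$, by a method that allows a large continuum, and Mekler \cite{Mekler} extended this to classes with a strong amalgamation property. Linear orders lack that property. Moreover, the argument of Kojman and Shelah rests on club guessing, which suggests that a forcing for linear orders should add many essentially new clubs. Forcing with the countable chain condition does not do so, while countable support iterations do not take the continuum past $\aleph_2$. Asper\'o and Mota \cite{AM} introduced iterations with side conditions that overcome this difficulty for various failures of club guessing; see also \cite{Aspero,AG}.

Our main result, Theorem~\ref{thm:main}, settles the remaining case. Starting from $\GCH$ and a regular $\kappa\geq\aleph_2$, we find a cofinality preserving extension in which $2^{\aleph_0}=\kappa$ and there is a universal linear order of size $\aleph_1$.

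The universal order is a lexicographically ordered tree built from $\aleph_1$ many Cohen generic branches. We embed $\kappa$ many trees into it with finite conditions. Whenever a node of one of these trees leaves a countable initial part, it is sent to a branch which is added later than the information needed to locate that node. Each such branch has to serve many embeddings, and the main difficulty is that two of them may need to move it in different directions. We avoid this by assigning to each embedding a set of times, in such a way that at any time at most one of the embeddings involved in an amalgamation is active.

Several ingredients have precedents. The use of generic targets, distributed over many maps by an almost disjoint family, appears in Shelah's work on graphs and, for entire functions, in the work of Schilhan and Weinert \cite{SW}. Preparing fast clubs in the ground model in order to reach a large continuum goes back to Abraham, Rubin and Shelah \cite{ARS}. Our side conditions are in the spirit of \cite{AM}, and the idea of controlling them by order types is due to Asper\'o \cite{Aspero}.

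Section~\ref{sec:prelim} fixes notation and the ground model. In Section~\ref{sec:tree} we introduce the generic tree and the finite approximations to embeddings. Section~\ref{sec:sparse} constructs the sets of times and involves no forcing. The iteration is defined and analysed in Section~\ref{sec:main}. We close with some questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ordered trees}

For $s,t\in\QQ^{<\omega_1}$ we write $s\subseteq t$ if $s$ is an initial segment of $t$. We write $s\lft t$ if $s$ and $t$ are $\subseteq$-incomparable and $s$ is smaller at the first place where they differ. The union of $\subsetneq$ and $\lft$ is the \emph{lexicographic order}, which is linear.

\begin{definition}
A \emph{code} is a one-to-one enumeration $\langle t_\xi:\xi<\omega_1\rangle$ of a set $T\subseteq\QQ^{<\omega_1}$ such that $t_0=\emptyset$ and, for every limit $\delta$, the set $T_\delta=\{t_\xi:\xi<\delta\}$ is closed under initial segments and under immediate successors in $T$. The $\subseteq$-maximal elements of $T$ are its \emph{leaves}. The \emph{diagram} of a finite $a\subseteq\omega_1$ is the list of the relations $\subsetneq$ and $\lft$ that hold among the $t_\xi$, $\xi\in a$.
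\end{definition}

If $\delta$ is a limit and all proper initial segments of $t\in T\setminus T_\delta$ lie in $T_\delta$, then $t$ has limit length.

\begin{lemma}\label{lem:code}
Every linear order of size $\aleph_1$ is isomorphic to the set of leaves of a code, ordered by $\lft$.
\end{lemma}

\begin{proof}
Enumerate the order as $\langle l_i:i<\omega_1\rangle$. Define $x_i\in\QQ^{i+1}$ by letting $x_i(k)$ be $-1$, $0$ or $1$ according to whether $l_i<l_k$, $l_i=l_k$ or $l_i>l_k$. Then $l_i<l_j$ implies $x_i\lft x_j$. Let $T$ consist of all initial segments of the $x_i$. Write $T$ as a continuous increasing union of countable sets with the required closure properties and infinite successive differences, and enumerate each difference in type $\omega$.
\end{proof}

\subsection{Forcing and clubs}

Our forcing notation is that of \cite{Jech}. For a club $C\subseteq\omega_1$, $C'$ is the club of its limit points and $C''=(C')'$. For a countable model $N$ we let $\delta_N=N\cap\omega_1$.

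\begin{prop}\label{prop:ground}
$(\GCH)$ Let $\kappa\geq\aleph_2$ be regular. There is a cofinality preserving extension in which $\CH$ holds, $2^{\aleph_1}=\kappa$, and for any fewer than $\kappa$ clubs of $\omega_1$ there is a club contained in each of them modulo a countable set.
\end{prop}

\begin{proof}
By \cite{CS}, there is a countably closed $\aleph_2$-cc forcing after which $2^{\aleph_1}=\kappa$ and any fewer than $\kappa$ functions from $\omega_1$ to $\omega_1$ are eventually dominated by a single one. If $h$ eventually dominates $\nu\mapsto\min(C\setminus(\nu+1))$, then every large enough limit ordinal closed under $h$ is in $C$.
\end{proof}

From now on, $V$ is a model as in Proposition~\ref{prop:ground}. We fix $\chi=(2^\kappa)^+$ and a well-order of $H(\chi)$, which is used to form Skolem hulls.

\section{A generic tree and finite embeddings}\label{sec:tree}

Let $I=\{(\nu,\mu):0<\mu\leq\nu<\omega_1\}$, ordered lexicographically. We will add a sequence $g_b\in\QQ^{<\omega_1}$ for each $b\in I$, and we put $g_*=\emptyset$. A \emph{label} is a pair $(b,\sigma)$ with $b\in I\cup\{*\}$ and $\sigma\in\QQ^{<\omega}$. Its \emph{value} is $g_b{}^\frown\sigma$. Its \emph{height} is $\nu$ if $b=(\nu,\mu)$, and $0$ if $b=*$. We use the same symbol for a label and its value. Let $Z_\mu$ be the set of values of labels of height less than $\mu$, and let $Z=\bigcup_{\mu<\omega_1}Z_\mu$.

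Consider the finite support iteration along $I$ which at $(\nu,\mu)$ forces with the countable poset $(Z_\mu,\supseteq)$, and let $g_{(\nu,\mu)}$ be the union of the generic chain. As conditions we use the finite functions $p$ such that each $p(\nu,\mu)$ is a label of height less than $\mu$. Let $\BB$ be the product of this iteration with the forcing adding $\kappa$ Cohen reals. The second factor only serves to enlarge the continuum. Our universal order will be $Z$ with the lexicographic order.

\begin{lemma}\label{lem:Z}
Let $b=(\nu,\mu)\in I$.
\begin{enumerate}
\item $Z_\mu$ is closed under initial segments and under appending a rational. It contains every proper initial segment of $g_b$.
\item The value of a label is in $Z_\mu$ iff its height is less than $\mu$.
\item Let $b\in\dom p$ and let $x$ be a label of height less than $\nu$. If $p$ forces one of the relations $x\subseteq g_b$, $x\lft g_b$, $g_b\lft x$, then it forces the same relation with $p(b)$ in place of $g_b$.
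\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows by induction on $\mu$. By genericity $g_{(\nu,\mu)}\notin Z_\nu$, which together with (1) gives (2). For (3), the values of $x$ and $p(b)$ are determined before stage $b$. If $p(b)\subsetneq x$, then both $g_b\lft x$ and $x\lft g_b$ are still possible at that stage, contrary to the assumption. So either $x\subseteq p(b)$ or the two are incomparable, and the claim follows.
\end{proof}

Let $L$ be a finite set of countable limit ordinals, called \emph{levels}, each of which is declared either \emph{open} or \emph{closed}. We consider finite functions $f$ from $\omega_1\setminus\{0\}$ to labels, in which some of the pairs $(\xi,y)\in f$ are marked as \emph{exits}.

\begin{definition}
Such an $f$ is \emph{adapted} to $L$ if the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item If $(\xi,y)\in f$, then some level exceeds $\xi$, and for every $\delta\in L$ we have $\xi<\delta$ iff $y$ has height less than $\delta$.
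\item Every exit has the form $(\xi,g_{(\nu,\mu)})$ with $\mu\in L$ and $\mu\leq\xi<\nu$. We call $\nu$ its \emph{time} and $\mu$ its \emph{bound}. Distinct exits have distinct times.
\end{enumerate}
The \emph{time} of a pair $(\xi,y)$ that is not an exit is the least level above $\xi$.
\end{definition}

Adaptedness makes sense in $V$. The next notion refers to an extension containing $Z$ and a code $\langle t_\xi:\xi<\omega_1\rangle$. We call $\xi$ the \emph{index}, $t_\xi$ the \emph{source} and $y$ the \emph{image} of the pair $(\xi,y)$.

\begin{definition}
An adapted $f$ is \emph{correct} if the following hold.
\begin{enumerate}[label=(C\arabic*)]
\item The map sending each source to its image, and $\emptyset$ to $\emptyset$, preserves $\subsetneq$ and $\lft$.
\item If $t$ is the source of an exit with bound $\mu$, then all proper initial segments of $t$ are in $T_\mu$. If $\mu$ is open, their indices are unbounded in $\mu$.
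\item Let $(\xi,y)\in f$ and $\delta\in L$. Suppose that either this pair is an exit with bound greater than $\delta$, or it is not an exit and $\delta\leq\xi$. Then there is an exit with index $\eta\geq\delta$ such that $t_\eta\subsetneq t_\xi$.
\end{enumerate}
\end{definition}

Suppose that $t\in T$ is non-empty and is not an initial segment of any source. We say that $y$ \emph{matches} $t$ if for all $(\xi,x)\in f$,
$$t_\xi\subsetneq t\Rightarrow x\subseteq y,\qquad t_\xi\lft t\Rightarrow x\lft y,\qquad t\lft t_\xi\Rightarrow y\lft x.$$
In this case, (C1) is preserved when $t$ is sent to any proper extension of $y$.

\begin{lemma}\label{lem:match}
Let $f$ be correct and $\mu\in L$.
\begin{enumerate}
\item If $\xi\in\dom f$ and $\xi\geq\mu$, then the shortest initial segment of $t_\xi$ outside $T_\mu$ is the source of an exit with bound at most $\mu$.
\item If $t$ is as above and its proper initial segments are in $T_\mu$, then some $y\in Z_\mu$ matches $t$.
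\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply (C3) with $\delta=\mu$ as long as possible. We arrive at an exit with index at least $\mu$ and bound at most $\mu$, and (C2) applies to it.

For (2), the sources of the exits in (1) are incomparable with $t$. So it suffices to consider these exits and the pairs with index less than $\mu$. All proper initial segments of their images are in $Z_\mu$. Let $s$ be the longest initial segment of $t$ that is a source or empty, and let $x\in Z_\mu$ be its image. Any $y\supseteq x$ is correctly placed with respect to the pairs whose source does not properly extend $s$.

Divide the images of the remaining pairs into sets $A$ and $B$, according to whether the source is to the left or to the right of $t$. They all properly extend $x$, and $a\lft a'$ for $a\in A$, $a'\in B$. If $A$ or $B$ is empty, let $y=x^\frown q$ for a very small or a very large rational $q$. Otherwise, let $v$ be a sequence of maximal length which is an initial segment of both an element of $A$ and an element of $B$. Then $x\subseteq v\in Z_\mu$, and no element of $A\cup B$ is an initial segment of $v$. The elements of $A$ that do not extend $v$ are to its left, and those of $B$ are to its right. Among the elements that extend $v$, the maximality of $v$ implies that those of $A$ continue with smaller rationals than those of $B$. Let $y=v^\frown q$ for some $q$ strictly in between.
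\end{proof}

\section{Fast clubs and sparse sets}\label{sec:sparse}

We define clubs $C_\beta$ and closure operations $\cl_\beta$ by recursion on $\beta<\kappa$. At each stage $\beta\leq\kappa$ we are given a parameter $z_\beta\in H(\chi)$, which may depend on the earlier stages and will be specified in Section~\ref{sec:main}. Put
$$\pi_\beta=(\beta,z_\beta,\langle\cl_\gamma,C_\gamma:\gamma<\beta\rangle).$$
For countable $a\subseteq\kappa$, let $N_\beta(a)$ be the Skolem hull of $a\cup\{\pi_\beta\}$ in $H(\chi)$ and let $\cl_\beta(a)=N_\beta(a)\cap\kappa$. For $\nu<\omega_1$ let
$$H_\beta(\nu)=N_\beta(\nu)\cap\beta,\qquad \varepsilon_\beta(\nu)=\max(\nu,\otp H_\beta(\nu)).$$
By our choice of $V$, for $\beta<\kappa$ there is a club $C_\beta$ such that
\begin{itemize}
\item every $\nu\in C_\beta$ is closed under $\varepsilon_\beta$ and satisfies $N_\beta(\nu)\cap\omega_1=\nu$,
\item for each finite $a\subseteq\beta$, all but countably many $\nu\in C_\beta$ satisfy $N_\beta(a\cup\nu)\cap\omega_1=\nu$.
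\end{itemize}
The set of times of the $\beta$-th embedding will be $S_\beta=C_\beta\setminus C_\beta'$.

Suppose that $N\preccurlyeq H(\chi)$ is countable, $\pi_\beta\in N$ and $\gamma\in N\cap\beta$. By elementarity,
\begin{equation}\label{eq:N}
\delta_N\in C_\gamma'',\qquad \delta_N\notin S_\gamma,\qquad H_\gamma(\delta_N)\subseteq N.
\end{equation}

\begin{definition}
Let $\delta<\omega_1$ and let $X\subseteq\kappa$ be countable. Define $X_\nu$ for $\delta\leq\nu<\omega_1$ by $X_\delta=X$,
$$X_{\nu+1}=X_\nu\cup\bigcup\{H_\gamma(\nu):\gamma\in X_\nu,\ \nu\in S_\gamma\},$$
and unions at limits. The pair $(\delta,X)$ is \emph{sparse} if for every $\nu\geq\delta$ there is at most one $\gamma\in X_\nu$ with $\nu\in S_\gamma$.
\end{definition}

The set $X_\nu$ will contain all the embeddings that must be altered before time $\nu$ as a consequence of altering those in $X$ below $\delta$. From \eqref{eq:N} we get, for $\nu\in C_\beta$ and $\delta\leq\rho\leq\nu$,
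\begin{equation}\label{eq:bound}
X\subseteq H_\beta(\nu)\cup\{\beta\}\quad\Longrightarrow\quad X_\rho\subseteq H_\beta(\nu)\cup X.
\end{equation}

\begin{prop}\label{prop:sparse}
Let $\beta\leq\kappa$.
\begin{enumerate}
\item If $N\preccurlyeq H(\chi)$ is countable and $\pi_\beta\in N$, then $(\delta_N,N\cap\beta)$ is sparse.
\item Let $\beta<\kappa$, $\delta\in C_\beta$ and $A\in[\beta]^{\leq\omega}$. If $N_\beta(A\cup\nu)\cap\omega_1=\nu$ for all $\nu\in C_\beta\setminus\delta$, then $(\delta,A\cup\{\beta\})$ is sparse.
\end{enumerate}
In particular, $(\delta,H_\beta(\delta))$ and $(\delta,H_\beta(\delta)\cup\{\beta\})$ are sparse for all $\beta<\kappa$ and $\delta\in C_\beta$.
\end{prop}

\begin{proof}
We use induction on $\beta$. For (1), every element of $X_\nu$ is generated from a single element of $X$. So it suffices to show that $(\delta_N,(N\cap\eta)\cup\{\eta\})$ is sparse for each $\eta\in N\cap\beta$. For finite $a\subseteq N\cap\eta$, the set of $\nu\in C_\eta$ with $\cl_\eta(a\cup\nu)\cap\omega_1\neq\nu$ is a countable element of $N$, hence a subset of $\delta_N$. Thus (2) for $\eta$ applies to $A=N\cap\eta$.

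For (2), let $X=A\cup\{\beta\}$ and fix $\nu\geq\delta$. Let $\nu_0=\max(C_\beta\cap[\delta,\nu])$ and $N=N_\beta(A\cup\nu_0)$, so that $\delta_N=\nu_0$. Put $Y=N\cap\beta$ and compute $Y_\nu$ starting from $\nu_0$. We have $H_\beta(\nu_0)\subseteq Y$, so $X_{\nu_0}\subseteq Y\cup\{\beta\}$ by \eqref{eq:N}. Since $S_\beta$ misses $(\nu_0,\nu]$, it follows that $X_\nu\subseteq Y_\nu\cup\{\beta\}$. By (1), at most one $\gamma\in Y_\nu$ has $\nu\in S_\gamma$. If $\nu\in S_\beta$, then $\nu=\nu_0$ and by \eqref{eq:N} there is no such $\gamma$.
\end{proof}

\section{A universal linear order with arbitrarily large continuum}\label{sec:main}

\subsection{Adding the embeddings}

We define posets $\PP_\alpha$ by recursion on $\alpha\leq\kappa$. Once $\PP_\beta$ is defined, for $\beta<\kappa$, a bookkeeping function hands us a $\PP_\beta$-name $\dot T^\beta$ for a code. We then let $z_\beta=(\PP_\beta,\dot T^\beta)$ and obtain $N_\beta$, $H_\beta$, $C_\beta$ and $S_\beta$ from Section~\ref{sec:sparse}. At the end we let $z_\kappa=\PP_\kappa$. At coordinate $\beta$, sources, diagrams and correctness refer to $\dot T^\beta$.

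\begin{definition}\label{def:P}
A condition in $\PP_\alpha$ is a tuple $r=(p,\Sigma,\langle B_\beta,f_\beta:\beta<\alpha\rangle)$ with the following properties.
\begin{enumerate}
\item $p\in\BB$, and $\supp r=\{\beta:B_\beta\cup f_\beta\neq\emptyset\}$ is finite.
\item $\Sigma$ is a finite set of triples $(\delta,\varepsilon,X)$ with $\delta\leq\varepsilon<\omega_1$, $X\subseteq\alpha$ and $\otp X\leq\varepsilon$. If $(\delta',\varepsilon',X')\in\Sigma$ as well and $\delta<\delta'$, then $\varepsilon<\delta'$. For $\beta\in X$ we require $\delta\in C''_\beta$ and $H_\beta(\delta)\subseteq X$, and we call $\delta$ an \emph{open level} at $\beta$.
\item $B_\beta$ is a finite set of intervals $(\zeta,\delta)$, called \emph{blocks}. Here $\delta\in C'_\beta$ is not an open level at $\beta$, and we call it a \emph{closed level} at $\beta$. The ordinal $\zeta$ is the largest level at $\beta$ below $\delta$, or $0$ if there is none.
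\item $f_\beta$ is adapted to the set of levels at $\beta$. For each of its exits $(\xi,g_{(\nu,\mu)})$ we have $\nu\in S_\beta$ and $(\nu,\mu)\in\dom p$.
\item If $\tau$ is a level or the time of an exit at $\beta$, then there is $(\tau,\varepsilon,X)\in\Sigma$ with $H_\beta(\tau)\subseteq X$.
\item For $\beta<\alpha$, $r\rest\beta\in\PP_\beta$. If $\tau$ is the time of a pair in $f_\beta$, then $r$ $\tau$-forces at $\beta$ that the pairs in $f_\beta$ of time at most $\tau$ form a correct function.
\end{enumerate}
Here $r\rest\beta$ is obtained by dropping the coordinates from $\beta$ on and replacing each $(\delta,\varepsilon,X)$ by $(\delta,\varepsilon,X\cap\beta)$. We say that $r$ \emph{$\tau$-forces} a statement at $\beta$ if there are finitely many conditions in $\PP_\beta\cap N_\beta(\tau)$, called \emph{witnesses}, all extended by $r\rest\beta$, such that the statement holds for every $\PP_\beta$-generic filter containing $p$ and the witnesses.

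We let $r'\leq r$ if $p'\leq p$, every $(\delta,\varepsilon,X)\in\Sigma$ has a counterpart $(\delta,\varepsilon,X')\in\Sigma'$ with $X\subseteq X'$, and $B_\beta\subseteq B'_\beta$ and $f_\beta\subseteq f'_\beta$ for all $\beta$, the old pairs keeping their marking.
\end{definition}

Blocks are promises that no further level will appear in a certain interval. A statement that is $\tau$-forced remains so when $\tau$ is increased or the condition is extended. Hence, when we extend a condition and verify (6) by induction on $\beta$, only the coordinates with new levels or new pairs need attention.

In particular, $p$ can always be strengthened freely. So $\BB$ is a complete subforcing of $\PP_\alpha$, and a statement about $Z$ that is forced by $r$ is forced by $p$. Similarly, if $s\leq r\rest\beta$ in $\PP_\beta$, then adding to $s$ the triples of $r$ and its coordinates from $\beta$ on gives a common extension of $s$ and $r$. Thus $\PP_\beta$ is a complete subforcing of $\PP_\alpha$. Also $\PP_\kappa=\bigcup_{\beta<\kappa}\PP_\beta$. From now on, conditions are taken from $\PP_\kappa$.

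\begin{lemma}\label{lem:cc}
$\PP_\kappa$ is $\aleph_2$-cc.
\end{lemma}

\begin{proof}
To each condition assign the union of its support and of the sets occurring in its triples. Among any $\aleph_2$ many conditions, $\CH$ and the $\Delta$-system lemma provide two with compatible first components, the same pairs $(\delta,\varepsilon)$, and the same levels, blocks and marked pairs at each coordinate common to the assigned sets. Their union is a condition, since at each coordinate it agrees with one of the two.
\end{proof}

\subsection{Tools for extending below a level}

The \emph{exit times} of $r$ are the times of its exits, at all coordinates. By (C3), if $\delta$ is a level at $\beta$ and all exit times are below $\delta$, then all pairs at $\beta$ have index below $\delta$.

\begin{definition}
A condition $r'\leq r$ is a \emph{$(\rho,Y)$-extension} of $r$ if
\begin{itemize}
\item $p'$ and $p$ agree at all $(\nu,\mu)\in I$ with $\nu\geq\rho$,
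\item new levels and pairs occur only at coordinates $\gamma\in Y$, and each new level and each index of a new pair at $\gamma$ is smaller than some level $\delta\leq\rho$ of $r$ at $\gamma$.
\end{itemize}
\end{definition}

This relation is transitive, and it is preserved when $\rho$ and $Y$ are enlarged.

\begin{lemma}\label{lem:reflect}
Let $\beta\leq\kappa$, let $N\preccurlyeq H(\chi)$ be countable with $\pi_\beta\in N$, and let $\delta=\delta_N$. Suppose that $r$ has a triple $(\delta,\varepsilon,X)$ with $N\cap\beta\subseteq X$ and that all its exit times are below $\delta$. Then for every dense $D\subseteq\PP_\beta$ in $N$, some $(\delta,N\cap\beta)$-extension of $r$ extends an element of $D\cap N$.
\end{lemma}

\begin{proof}
Pick $r^+\leq r\rest\beta$ in $D$ and let $a=N\cap\supp r^+$. Let $E$ be the set of $s\in D$ such that
\begin{itemize}
\item the first component of $s$ extends the restriction of $p$ to the coordinates in $N$,
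\item at each $\gamma\in a$, $s$ has all the pairs of $r$, and all the open levels and blocks of $r$ below $\delta$,
\item the requirement on $\delta$'s and $\varepsilon$'s in Definition~\ref{def:P}(2) holds between the triples of $s$ and the triples $(\delta',\varepsilon',X')$ of $r$ with $\delta'<\delta$.
\end{itemize}
In the last item $\varepsilon'<\delta$, and the sets $X'$ play no role. So $E\in N$. Now $r^+\in E$ and $\supp r^+\setminus a$ is disjoint from $N$. By elementarity, every countable set is disjoint from $\supp s\setminus a$ for some $s\in E$. Hence $N$ contains a sequence $\langle s_i:i<\omega_1\rangle$ in $E$ for which the sets $\supp s_i\setminus a$ are pairwise disjoint. After thinning out, they have the same size $n$, and for each $k<n$ their $k$-th elements increase with $i$.

Given $k<n$ and a triple $(\delta',\varepsilon',X')$ of $r$ with $\delta'<\delta$, the set of $i$ for which this $k$-th element is in $X'$ has order type at most $\varepsilon'<\delta$. As $\delta$ is indecomposable, finitely many such sets do not cover it. So there is $s=s_i\in N$ such that $r$ has no level below $\delta$ at any coordinate in $\supp s\setminus a$.

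Take the union of $s$ and $r$, where in the first component we use $s$ on the coordinates in $N$ and $r$ on the others. Coordinates outside $N\cap\beta$ are as in $r$. At a coordinate in $a\cup\supp s$, the union agrees with $s$ below the open level $\delta$, and from $\delta$ on it has only the levels and blocks of $r$. These affect neither the times nor the correctness of the pairs. At the remaining coordinates there are no blocks or pairs. So the union is a condition as required.
\end{proof}

We mostly use this for $N=N_\beta(\tau)$ and a dense set deciding some fact about $\dot T^\beta$ with parameters below $\tau$. The answer is then $\tau$-forced, and we say that we have \emph{$\tau$-decided} the fact.

\begin{lemma}\label{lem:room}
Let $\delta$ be a level of $r$ at $\beta$ and let all exit times of $r$ be below $\delta$. For all large enough $\nu\in C_\beta\cap\delta$, adding the triple $(\nu,\varepsilon_\beta(\nu),H_\beta(\nu))$ to $r$ gives a $(\delta,H_\beta(\delta))$-extension. If $\delta$ is open at $\beta$ and $\nu\in C'_\beta$, we may also add a block ending in $\nu$ at $\beta$.
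\end{lemma}

\begin{proof}
Take $\nu$ above all ordinals less than $\delta$ that occur as levels, indices or heights of labels in $r$, or as second entries of its triples. The new triple satisfies Definition~\ref{def:P}(2), by \eqref{eq:N} and since $\varepsilon_\beta(\nu)<\delta$. At each coordinate $\gamma$ where $\nu$ becomes a level, $\delta$ is an open level. So $\nu$ is not in a block at $\gamma$, and it lies above all pairs there. The only effect is that pairs of time $\delta$ now have time $\nu$. Since $N_\gamma(\delta)=\bigcup_{\nu<\delta}N_\gamma(\nu)$, the finitely many relevant witnesses are in $N_\gamma(\nu)$ for large $\nu$.
\end{proof}

\subsection{Tools for removing and restoring exits}

Let $r|\nu$ be obtained from $r$ by deleting all exits of time at least $\nu$ and all other pairs of time greater than $\nu$. The first component, the triples and the blocks are kept. Then $r|\nu$ is a condition. Indeed, all pairs of a witness in $N_\beta(\tau)$ have time less than $\tau$, and times can only decrease under extension. So for $\tau\leq\nu$, everything that is $\tau$-forced by $r$ is $\tau$-forced by $r|\nu$.

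Let $\rho(r,\delta)$ be the least $\rho\geq\delta$ that exceeds all exit times of $r$. The following lemma is the core of the proof.

\begin{lemma}\label{lem:core}
Let $r$ be a condition, $\delta<\omega_1$ and $\rho=\rho(r,\delta)$.
\begin{enumerate}[label=(\Alph*)]
\item Suppose that $(\delta,X)$ is sparse and that $\delta$ is a level of $r$ at every coordinate in $X$. Then there is $r^*\leq r|\delta$, with all exit times below $\delta$, such that for every $(\delta,X)$-extension $u$ of $r^*$ there is a $(\rho,X_\rho)$-extension $r'$ of $r$ with $r'\leq u$.

If $X$ has a largest element $\beta$, then in addition $r^*$ and $r$ have the same levels at $\beta$, and each new level of $r'$ at $\beta$ is less than or equal to a new level of $u$ at $\beta$.
\item Suppose that $\delta^-<\delta$ are consecutive levels of $r$ at $\beta$ and $\xi\in[\delta^-,\delta)$. Let $X=H_\beta(\delta)\cup\{\beta\}$. Then there is a $(\rho,X_\rho)$-extension of $r$ that has an exit at $\beta$ with index $\eta\in[\delta^-,\delta)$ and forces $t_\eta\subseteq t_\xi$. All its new levels at $\beta$ are below $\delta^-$.
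\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\rho$, proving first (A) and then (B).

\medskip
\noindent\emph{Proof of (A).} If $\rho=\delta$, let $r^*=r$ and $r'=u$. Otherwise $\rho=\nu+1$, where $\nu\geq\delta$ is the largest exit time of $r$. By sparseness, at most one $\gamma\in X_\nu$ carries an exit of time $\nu$. If there is none, put $r_1=r|\nu$ and skip Steps 1, 3 and 4. Otherwise let $(j,g_b)$ be this exit, where $b=(\nu,\mu)$. Then $H_\gamma(\nu)\subseteq X_\rho$, and by \eqref{eq:N} no other coordinate in $X_\rho$ carries an exit of time $\nu$.

Until the end of Step 4, we only form $(\nu,X_\rho)$-extensions of $r|\nu$. They leave $p(b)$ unchanged. Their exit times are below $\nu$, so Lemma~\ref{lem:reflect} for $N_\gamma(\nu)$ and the inductive hypothesis are available. Moreover, none of their sources at $\gamma$ extends $t_j$. To see this, let $\delta_\gamma\leq j$ be the largest level at $\gamma$ below $\nu$. Each such source either is in $T_{\delta_\gamma}$ or belongs to an exit with bound at most $\delta_\gamma$, so its proper initial segments are in $T_{\delta_\gamma}$.

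\smallskip
\emph{Step 1: Reserving a place for $g_b$.} Since $t_j$ has limit length, there is $t_w\subsetneq t_j$, non-empty, which properly extends every source of $r|\nu$ at $\gamma$ that is below $t_j$ and is incomparable with the others. By (C2), $w<\mu$. Extend $r|\nu$ so as to $\nu$-decide such a $w$, together with the diagram of $j$, $w$ and the indices at $\gamma$.

The resulting condition still forces that the pairs of $r$ at $\gamma$ of time at most $\nu$ satisfy (C1). So its first component decides the position of $g_b$ relative to the other images, in accordance with the diagram. By Lemma~\ref{lem:Z}(3), it forces that $p(b)$ matches $t_j$, and hence $t_w$. Put $y=p(b)^\frown0$. Adding $(w,y)$, not marked as an exit, preserves (C1). If there is a level below $\mu$, apply (C3) to $(j,g_b)$ and the largest such level. We get an exit whose source is below $t_w$ and whose image is below $y$. This shows that $(w,y)$ satisfies (A1) and (C3). Its time is $\mu$.

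Before adding the pair we must secure clause (6) of Definition~\ref{def:P}. Let $\tau$ run through $\mu$ and the times in $(\mu,\nu)$ of pairs at $\gamma$. Apply the inductive hypothesis (A) to $(\tau,H_\gamma(\tau))$, obtaining $u$ from Lemma~\ref{lem:reflect}, in order to $\tau$-decide the diagram of $w$ and the indices of the pairs of time at most $\tau$. By \eqref{eq:bound} these are $(\nu,H_\gamma(\nu))$-extensions, so coordinate $\gamma$ does not change. The decisions agree with the diagram already forced. Now add $(w,y)$ and call the resulting condition $r_1$.

\smallskip
\emph{Step 2: The extension below $\delta$.} Let $r^*$ be given by the inductive hypothesis (A) for $r_1$ and $(\delta,X)$. For a $(\delta,X)$-extension $u$ of $r^*$, we obtain a $(\nu,X_\nu)$-extension $r_2$ of $r_1$ with $r_2\leq u$.

\smallskip
\emph{Step 3: Restoring \textup{(C3)} for $j$.} If $r_2$ has no level below $\mu$ at $\gamma$, or if the largest such level $\mu^-$ is already a level of $r$, there is nothing to do. Otherwise $\mu$ is open. By (C2) we can $\nu$-decide an index $\xi\in[\mu^-,\mu)$ with $t_\xi\subsetneq t_j$. Apply the inductive hypothesis (B) to $\mu^-$, $\mu$ and $\xi$. By \eqref{eq:bound} the result is a $(\nu,H_\gamma(\nu)\cup\{\gamma\})$-extension. In it, $\mu^-$ is still the largest level below $\mu$, and some exit with index at least $\mu^-$ has its source below $t_j$.

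\smallskip
\emph{Step 4: Moving $g_b$ into place.} Now $\nu$-decide the diagram of $j$ and all current indices at $\gamma$. By Lemma~\ref{lem:match}(2), it is forced that some $y'\in Z_\mu$ matches $t_j$. Given the diagram, this is a statement about labels of height less than $\nu$. So we can fix such a label $y'$ by strengthening the first component at coordinates $(\nu',\mu')$ with $\nu'<\nu$ only. Since $t_w\subsetneq t_j$, it is forced that $p(b)\subseteq y\subseteq y'$. We may therefore replace $p(b)$ by $y'$. It is then $\nu$-forced that the current pairs at $\gamma$, together with the exit $(j,g_b)$, form a correct function.

\smallskip
\emph{Step 5: Restoring the deleted pairs.} Let $r'$ be obtained by putting back all pairs deleted in passing from $r$ to $r|\nu$. We check by induction on the coordinate $\eta$ that $r'$ is a condition. If the levels and pairs at $\eta$ are those of $r$, the old witnesses suffice. This covers all $\eta\notin X_\rho$, including those that also use $g_b$.

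Otherwise $\eta\in X_\rho$, and all new levels and indices at $\eta$ are below the largest level $\delta_\eta\leq\nu$ of $r$ at $\eta$. So the function at $\eta$ is adapted, and the restored pairs keep their times. Clause (6) holds for times up to $\nu$, using Step 4 when $\eta=\gamma$. A pair of time greater than $\nu$ is not an exit, and its index is at least $\delta_\eta$. By (C3) in $r$, its source and image extend those of an exit $e$ with index at least $\delta_\eta$. The time of $e$ is at most $\nu$, and neither the source nor the image of a new pair extends that of $e$. So a new pair has the same position relative to our pair as relative to $e$, on both sides. Also, $e$ witnesses (C3) for the new levels. Thus correctness up to a time $\tau>\nu$ follows from correctness up to $\tau$ in $r$ and correctness up to $\nu$ in $r'$, and so it is $\tau$-forced.

Hence $r'$ is a $(\rho,X_\rho)$-extension of $r$ below $u$. Finally, let $\beta=\max X$, so that $\gamma\leq\beta$. Outside Step 2, levels are added at $\beta$ only in Step 3 when $\gamma=\beta$, and then they lie below the new level $\mu^-$ of $r_2$. The additional assertion therefore follows from the inductive hypothesis.

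\medskip
\noindent\emph{Proof of (B).} By Proposition~\ref{prop:sparse} and (A), including its additional assertion, we may assume that all exit times of $r$ are below $\delta$, and we have to find a $(\delta,X)$-extension. Below we apply the lemma at levels $\mu\leq\delta^-$ to conditions $s$ whose exit times are below $\delta$. Then $\rho(s,\mu)<\delta$, so the inductive hypothesis is available, and by \eqref{eq:bound} it yields $(\delta,X)$-extensions. These add no pair at $\beta$ with index at least $\delta^-$.

First $\delta$-decide the index $\eta\in[\delta^-,\delta)$ of the shortest initial segment of $t_\xi$ outside $T_{\delta^-}$. Also $\delta$-decide the least $\zeta\leq\delta^-$ exceeding the indices of all proper initial segments of $t_\eta$. If $\eta$ is already the index of an exit, we are done. Otherwise, by Lemma~\ref{lem:match}(1), $t_\eta$ is not an initial segment of any source.

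Let $\mu$ be the least level with $\mu\geq\zeta$. Suppose that $\mu$ is open and $\zeta<\mu$. Apply (A) to $(\mu,H_\beta(\mu)\cup\{\beta\})$, and use Lemma~\ref{lem:room} to let $u$ have exactly one new level at $\beta$, a closed level $\mu'\in C'_\beta\cap[\zeta,\mu)$. This is possible since $\mu\in C''_\beta$. In the resulting condition, all new levels at $\beta$ are at most $\mu'$ and none lies inside the new block. So $\mu'$ is now the least level that is at least $\zeta$, and we rename it $\mu$. In all cases, either $\mu$ is closed or $\mu=\zeta$.

If there is a level below $\mu$, let $\mu^-$ be the largest one. Then $\mu^-<\zeta$, so we can $\delta$-decide some $\xi'\in[\mu^-,\mu)$ with $t_{\xi'}\subsetneq t_\eta$. Apply (B) to $\mu^-$, $\mu$ and $\xi'$. The level $\mu^-$ remains the largest one below $\mu$, and we obtain an exit with index at least $\mu^-$ whose source is below $t_\eta$.

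Next $\delta$-decide the diagram of $\eta$ and all indices at $\beta$. As in Step 4, fix a label $y\in Z_\mu$ that matches $t_\eta$. Choose $\nu\in S_\beta\cap\delta$ above $\eta$ and all exit times, so large that Lemma~\ref{lem:room} applies, $(\nu,\mu)$ is not in the domain of the first component, and the witnesses for our decisions are in $N_\beta(\nu)$. Add the triple $(\nu,\varepsilon_\beta(\nu),H_\beta(\nu))$, give the first component the value $y$ at $(\nu,\mu)$, and add $(\eta,g_{(\nu,\mu)})$ as an exit. Then (C1) holds by the choice of $y$, (C2) by the choice of $\mu$, and (C3) by the previous paragraph. The facts about $t_\eta$ used here are $\nu$-forced, so we have a condition as required.
\end{proof}

\subsection{The main theorem}

\begin{lemma}\label{lem:proper}
$\PP_\kappa$ is proper.
\end{lemma}

\begin{proof}
Let $N\preccurlyeq H(\chi)$ be countable with $\pi_\kappa\in N$, and let $q\in N$ be a condition. Put $\delta=\delta_N$ and $X=N\cap\kappa$, and add the triple $(\delta,\otp X,X)$ to $q$. By \eqref{eq:N}, and since everything in $q$ lies below $\delta$, this gives a condition $q^+$.

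Let $r\leq q^+$ and let $D\in N$ be dense. By Proposition~\ref{prop:sparse}, $(\delta,X)$ is sparse. Let $r^*$ be as in Lemma~\ref{lem:core}(A). By Lemma~\ref{lem:reflect}, some $(\delta,X)$-extension of $r^*$ extends an element of $D\cap N$, and this extension is compatible with $r$. So $q^+$ is $(N,\PP_\kappa)$-generic.
\end{proof}

\begin{lemma}\label{lem:total}
For every $\beta<\kappa$, $\PP_\kappa$ forces that the leaves of $\dot T^\beta$ embed into $Z$ by a map preserving $\lft$.
\end{lemma}

\begin{proof}
By (C1) it suffices to show that if $r$ forces that $t_\xi$ is a leaf, then some extension of $r$ has $\xi\in\dom f_\beta$. Adding a triple $(\delta,\varepsilon,H_\beta(\delta)\cup\{\beta\})$ with $\delta\in C''_\beta$ large, we may assume that $r$ has a level above $\xi$ at $\beta$. Let $\delta$ now denote the least such level. If it has a preceding level $\delta^-$, then by Lemma~\ref{lem:core}(B) we may assume that $r$ has an exit with index $\eta\in[\delta^-,\delta)$ and forces $t_\eta\subseteq t_\xi$.

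Let $r^*$ be given by Lemma~\ref{lem:core}(A) for $\delta$ and $X=H_\beta(\delta)\cup\{\beta\}$. Extend $r^*$ so as to $\delta$-decide the diagram of $\xi$ and the indices at $\beta$. This extension is compatible with $r$. So according to the diagram, no source properly extends $t_\xi$, and $t_\eta\subseteq t_\xi$ if $\eta$ is defined. If $\xi$ is not yet an index, use Lemma~\ref{lem:match}(2) to fix $y\in Z_\delta$ that matches $t_\xi$, and add the pair $(\xi,y^\frown0)$, not marked as an exit. It satisfies (A1) and (C3), by means of $\eta$ if $\delta^-$ exists, and its time is $\delta$. We have obtained a $(\delta,X)$-extension of $r^*$, which is compatible with $r$.
\end{proof}

\begin{thm}\label{thm:main}
$(\GCH)$ Let $\kappa\geq\aleph_2$ be regular. There is a forcing extension with the same cardinals and cofinalities in which
\begin{enumerate}
\item $2^{\aleph_0}=2^{\aleph_1}=\kappa$,
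\item there is a universal linear order of size $\aleph_1$.
\end{enumerate}
\end{thm}

\begin{proof}
Pass to the model of Proposition~\ref{prop:ground} and force with $\PP_\kappa$. By Lemmas~\ref{lem:cc} and~\ref{lem:proper}, cardinals and cofinalities are preserved. We have $|\PP_\kappa|=\kappa=\kappa^{\aleph_1}$, so there are only $\kappa$ nice names for subsets of $\omega_1$. As $\BB$ adds $\kappa$ Cohen reals, (1) follows.

A code is determined by a subset of $\omega_1$. Since $\kappa\geq\aleph_2$ is regular, the chain condition shows that every code in the extension has a $\PP_\beta$-name for some $\beta<\kappa$. The usual bookkeeping therefore ensures that every code in the extension is the value of some $\dot T^\beta$. By Lemmas~\ref{lem:code} and~\ref{lem:total}, every linear order of size $\aleph_1$ embeds into the lexicographic order on $Z$, and $|Z|=\aleph_1$.
\end{proof}

Combining this with the theorem of Kojman and Shelah quoted in the introduction, we obtain the following.

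\begin{cor}
It is consistent, with the continuum arbitrarily large, that an uncountable regular $\lambda<2^{\aleph_0}$ carries a universal linear order if and only if $\lambda=\aleph_1$.
\end{cor}

\section{Open questions}

The regularity of $\kappa$ enters through the supply of fast clubs in Proposition~\ref{prop:ground}.

\begin{quest}
Is a universal linear order of size $\aleph_1$ consistent with a singular continuum, for instance with $2^{\aleph_0}=\aleph_{\omega_2}$?
\end{quest}

\begin{quest}
Can Martin's Axiom be added to the conclusion of Theorem~\ref{thm:main} when $\kappa>\aleph_2$?
\end{quest}

Step 1 of Lemma~\ref{lem:core} uses that the position of a node in an ordered tree can be reserved by a single shorter node. We do not know a substitute for this in partial orders.

\begin{quest}
Is a universal partial order of size $\aleph_1$ consistent with $2^{\aleph_0}>\aleph_2$?
\end{quest}

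\end{document}
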